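# The Berger–Tung bound is not sum-rate optimal for three Gaussian sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** For two correlated Gaussian sources, encoded separately and reconstructed under mean squared error constraints, the Berger–Tung scheme with Gaussian test channels attains the minimum sum rate. Whether this holds for more sources has been open. We show that it fails for three sources, even with unit variances, positive correlations and equal distortions, and that counterexamples exist at every distortion level. We then show that the Berger–Tung bound remains suboptimal for three Gaussian sources when arbitrary auxiliary variables on blocks of any fixed length are allowed. Finally, for $L$ sources the worst-case ratio of the Gaussian Berger–Tung sum rate to the true sum rate is $\Theta(\sqrt L)$, and the worst-case ratio of the true sum rate to the centralized rate is exactly $(1+\sqrt L)/2$.

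## 1. Introduction

### The problem

Let $Y=(Y_1,\dots,Y_L)\sim\mathcal N(0,\Sigma)$ be a memoryless source. Encoder $i$ sees a block of samples of $Y_i$ and sends a message to a common decoder. The decoder must reproduce each $Y_i$ with mean squared error at most $d_i>0$. Let $R(\Sigma,d)$ be the least asymptotically achievable sum of the rates, in nats.

A *$k$-letter scheme* is a tuple $U=(U_1,\dots,U_L)$ in which $U_i$ is generated from the block $Y_i^k$, with independent randomness for each $i$. Its rate and distortions are
$$r=\tfrac1k I(Y^k;U),\qquad D_i=\tfrac1k\operatorname{mmse}(Y_i^k\mid U),$$
where $\operatorname{mmse}(X\mid U)=\mathbb E|X-\mathbb E[X\mid U]|^2$.

Let $R_k(\Sigma,d)$ be the least rate obtainable at distortions $d$ from $k$-letter schemes, allowing time sharing and limits. Define $R_G(\Sigma,d)$ in the same way using only *Gaussian schemes* $U_i=\sqrt{t_i}\,Y_i+N_i$, with $t_i\ge0$ and independent standard normal $N_i$. The theorem of Berger and Tung [1, 2], extended to Gaussian sources by the usual quantization argument [18], gives
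$$R\le R_k\le R_1\le R_G .$$
Here $R_1$ is the Berger–Tung sum rate with unrestricted auxiliaries. In the Gaussian literature, "the Berger–Tung sum rate" usually means $R_G$. The basic question is whether $R=R_G$ always.

### Previous results

For $L=2$ the answer is yes, by Wagner, Tavildar and Viswanath [4], building on Oohama [3]. For $L\ge3$, equality is known in the following cases:

- Equal variances, equal positive correlations and equal distortions [4].
- Sufficiently small distortions, or weak dependence (Oohama [5, 6]; Wang, Chen and Wu [7]; Wang and Chen [9]).
- The semidefinite sufficient condition of [7], and its enlargement by Yang, Zhang and Xiong [8].

A many-help-one problem on trees is solved in [10]. The recent account in [11] lists only conditional results for more than two Gaussian sources.

The known negative results concern other problems. Following Körner and Marton [13], Krithivasan and Pradhan [12] showed that lattice codes can beat Gaussian schemes when the decoder wants the *difference* of two Gaussian sources. That is a three-source problem in which the third encoder is forced to be silent. Their example has no sum-rate gap, because the third encoder can describe the difference optimally by itself. For certain finite-alphabet sources, the Berger–Tung bound is known not to be tight [14, 15].

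To my knowledge, no Gaussian source with $R<R_G$ was known for any $L$.

### New results

Let $Y_1,B,C$ be independent standard normal variables. For $0<\rho<1$ and $\bar\rho=\sqrt{1-\rho^2}$, put
$$Y_2=\rho Y_1+\bar\rho B,\qquad Z=\frac{B+C}{\sqrt2},\qquad Y_3=\frac{Y_1+\varepsilon Z}{\sqrt{1+\varepsilon^2}}. \tag{1}$$
For $\varepsilon>0$, the covariance matrix $\Sigma_{\rho,\varepsilon}$ is positive definite, with unit diagonal and positive entries.

**Theorem 1.** For all $\rho,d\in(0,1)$, with $\mathbf d=(d,d,d)$,
$$\limsup_{\varepsilon\downarrow0}R_1(\Sigma_{\rho,\varepsilon},\mathbf d)<\liminf_{\varepsilon\downarrow0}R_G(\Sigma_{\rho,\varepsilon},\mathbf d).$$
In particular, $R<R_G$ for all sufficiently small $\varepsilon>0$.

One can append independent sources whose distortion constraints equal their variances. Together with [4], this shows that **$R=R_G$ for all $(\Sigma,d)$ if and only if $L\le2$.**

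Better auxiliary variables do not restore optimality.

**Theorem 2.** For every $k\ge1$ there is $\rho_k>0$ with the following property. If $0<\rho<\rho_k$ and $\varepsilon>0$ is sufficiently small, then for some distortion vector $d$,
$$R(\Sigma_{\rho,\varepsilon},d)\le R_k(\Sigma_{\rho,\varepsilon},d)-\rho^8/4 .$$

These three-source gaps are small, but with many sources the loss can be large. Let
$$R_c(\Sigma,d)=\min\Big\{\tfrac12\log\frac{\det\Sigma}{\det D'}:\ 0\prec D'\preceq\Sigma,\ D'_{ii}\le d_i\Big\}$$
be the rate of a single encoder that sees all the sources. Clearly $R_c\le R$.

**Theorem 3.** Let $c_L=(1+\sqrt L)/2$.

(a) For all $L\ge2$, $\Sigma\succ0$ and $d$, we have $R_G\le c_LR_c\le c_LR$. Moreover $\sup R/R_c=c_L$, the supremum being over all instances with $R_c>0$.

(b) For every $L\ge3$ there are $\Sigma\succ0$ and $d$ with $R_G\ge\frac{\sqrt{L-2}}{23}R>0$.

(c) For $L=2m$ with $m\ge3$ odd, there is a circulant $\Sigma\succ0$, with equal distortions, for which $R\le\log8$ and $R_G\ge\frac1{17}\log L$. The same bounds hold when only the total distortion is constrained.

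Part (c) disproves the last theorem of Section IV of [5], which asserts that a Gaussian scheme is sum-rate optimal for every cyclic shift invariant source at every distortion. The later paper [6] claims this only below a distortion threshold, and that claim is unaffected.

### The idea

An efficient low-rate description of a Gaussian variable flags the rare event $Y_1>\tau$; see Marco and Neuhoff [16]. Each flag costs $\tau^2/2+O(\log\tau)$ nats and saves about $\tau^2/2$ in suitably weighted distortion.

Encoders 1 and 3 see almost the same rare events. We let each flag about half of them, chosen according to the fine digits of its own observation. After binning, an event flagged by both is paid for only once, up to $\log 3$ nats.

Whether the two encoders tend to flag the same events or complementary ones depends on $Z$. The *union* of the flagged events therefore carries a constant bias in $Z$, and hence in $Y_2$. In the squared error this bias is multiplied by the shift of size $\tau$. The resulting gain, of order $\tau$, beats the $O(\log\tau)$ overhead.

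Nearly common components were used against the Berger–Tung bound for discrete sources in [14, 15], by different arguments.

## 2. Preliminaries

If a law $P$ has mean $m$, then $\mathrm{KL}(P\|\mathcal N(a,I))=\mathrm{KL}(P\|\mathcal N(m,I))+\frac12|m-a|^2$. Hence, for a standard normal vector $X$ and $m=\mathbb E[X\mid U]$,
$$I(X;U)-\tfrac12\mathbb E|m|^2=\mathbb E\,\mathrm{KL}\big(P_{X|U}\,\|\,\mathcal N(m,I)\big)\ge0. \tag{2}$$

A Gaussian scheme with $T=\operatorname{diag}(t_i)$ has rate $r(T)=\frac12\log\det(I+\Sigma T)$ and error covariance $D=D(T)=\Sigma(I+T\Sigma)^{-1}$. These satisfy
$$\frac{\partial r}{\partial t_j}=\tfrac12D_{jj},\qquad \frac{\partial D_{il}}{\partial t_j}=-D_{ij}D_{jl}. \tag{3}$$
For weights $w\ge0$, let
$$J_G(\Sigma,w)=\min_T\Big[r(T)+\tfrac12\sum_iw_iD_{ii}(T)\Big].$$
By convex duality,
$$R_G(\Sigma,d)=\sup_{w\ge0}\big[J_G(\Sigma,w)-\tfrac12w\cdot d\big]. \tag{4}$$

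Since $r(T)\ge\frac12\log(1+t_i\Sigma_{ii})$, the minimizers are bounded locally uniformly in $\Sigma$. So $J_G(\cdot,w)$ is continuous on the positive semidefinite matrices with positive diagonal, including the singular ones.

### The two flags

Let $\varphi$ and $Q$ be the standard normal density and upper tail. Fix $\tau>0$ and put $p=Q(\tau)$. In the model (1), encoders 1 and 3 use independent coins to generate bits $V_1,V_3$ with
$$\begin{aligned}
\Pr(V_1=1\mid Y)&=\mathbf 1\{Y_1>\tau\}\,\frac{1+\cos(Y_1/\varepsilon)}2,\\
\Pr(V_3=1\mid Y)&=\mathbf 1\{Y_1+\varepsilon Z>\tau\}\,\frac{1-\sin\big((Y_1+\varepsilon Z)/\varepsilon\big)}2 .
\end{aligned}$$
The second probability is a function of $Y_3$ alone. Put
$$V=\max(V_1,V_3),\qquad \Pi=\mathbf 1\{Y_1>\tau\}\Big(\frac34+\frac18\sin Z\Big).$$

**Lemma 1.** Let $F$ be a fixed integrable function of $(Y_1,B,C)$ and of further randomness independent of the coins. Then $\mathbb E[VF]\to\mathbb E[\Pi F]$ as $\varepsilon\downarrow0$.

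*Proof.* By dominated convergence, we may replace $\mathbf 1\{Y_1+\varepsilon Z>\tau\}$ by $\mathbf 1\{Y_1>\tau\}$. With $\theta=Y_1/\varepsilon$, the conditional probability that $V=1$ on $\{Y_1>\tau\}$ is then
$$1-\frac{(1-\cos\theta)(1+\sin(\theta+Z))}4=\frac34+\frac{\sin Z}8+\frac{\cos\theta}4-\frac{\sin(\theta+Z)}4+\frac{\sin(2\theta+Z)}8 .$$
The last three terms contribute $o(1)$, by the Riemann–Lebesgue lemma in the variable $Y_1$. ∎

If $\Pr(V=1)=q$, then $H(V_1,V_3)\le\chi(q):=h_b(q)+q\log3$, where $h_b$ is the binary entropy. Write $x_+=\max(x,0)$. We have $h_b(q)\le q\log(e/q)$ and $Q(x)\ge\varphi(x_+)/(1+x_+)$. Since $\log(3e\cdot\frac85\sqrt{2\pi})<4$, it follows that
$$q\ge\tfrac58Q(x)\quad\Longrightarrow\quad\chi(q)\le q\big[\tfrac12x_+^2+\log(1+x_+)+4\big]. \tag{5}$$

Finally, let $A'$ be centered, jointly Gaussian with $(Y_1,Z)$, and independent of $Y_1$. Then $(A',Z)$ is independent of $Y_1$, and Gaussian integration by parts gives
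$$\mathbb E[\Pi A']=\frac p8\,\mathbb E[A'\sin Z]=\frac{p}{8\sqrt e}\,\mathbb E[A'Z]. \tag{6}$$

## 3. Proof of Theorem 1

Consider a Gaussian scheme for the pair $(Y_1,Y_2)$ alone, with $2\times2$ error covariance $D$. The off-diagonal entry of $D^{-1}$ is $-c$, where $c=\rho/(1-\rho^2)$, for all $t_1,t_2$. Therefore
$$D_{12}=c\det D>0,\qquad \det D+c^2(\det D)^2=D_{11}D_{22}. \tag{7}$$

**Lemma 2.** Let $w_1,w_2>0$. Suppose that, over Gaussian schemes for the pair, $r+\frac12(w_1D_{11}+w_2D_{22})$ attains its minimum $J$ at a point with $t_1>0$. Then there are numbers $r^*,D_1^*,D_2^*$ with
$$r^*+\tfrac12(w_1D_1^*+w_2D_2^*)<J,$$
and one-letter schemes for $\Sigma_{\rho,\varepsilon}$ whose rate and three distortions are at most $(r^*,D_1^*,D_2^*,D_1^*)+o(1)$ as $\varepsilon\downarrow0$.

*Proof.* Let $G=(G_1,G_2)$ be the minimizing Gaussian scheme. Put $\hat Y_i=\mathbb E[Y_i\mid G]$ and $h_i=D_{1i}/\sqrt{D_{11}}>0$. By (3), stationarity in $t_1$ says that
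$$w_1h_1^2+w_2h_2^2=1. \tag{8}$$
Decompose the errors as
$$Y_1-\hat Y_1=h_1A,\qquad Y_2-\hat Y_2=h_2A+A'.$$
Here $A$ is standard normal and independent of $G$, and
$$A'=Y_2-\mathbb E[Y_2\mid Y_1,G]=\bar\rho\,\big(B-\mathbb E[B\mid Y_1,G]\big).$$
The variable $A'$ is independent of $Y_1$, and $\mathbb E[A'Z]=\bar\rho\operatorname{Var}(B\mid Y_1,G)/\sqrt2>0$. By (6), $\mathbb E[\Pi A']=\beta'p$, where $\beta'>0$ does not depend on $\tau$.

*The scheme.* Let $x=(\tau-\hat Y_1)/h_1$. This is a function of $G$, and $\{Y_1>\tau\}=\{A>x\}$. Take
$$U_1=(G_1,V_1),\qquad U_2=G_2,\qquad U_3=V_3 .$$
For $i=1,2$, estimate $Y_i$ by $\hat Y_i+h_ix_+V$. By Lemma 1, the mean squared errors converge to limits $D_i^*$ as $\varepsilon\downarrow0$. Estimate $Y_3$ by the estimate of $Y_1$. Its error tends to $D_1^*$, because $Y_3\to Y_1$ in $L^2$.

*Distortion.* Put $\kappa=w_2h_2>0$. Wherever $\Pi>0$ we have $x_+A\ge x_+^2$. Using (8),
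$$\begin{aligned}\tfrac12\sum_{i=1}^2w_i(D_i^*-D_{ii})&=\mathbb E\big[\Pi\big(\tfrac12x_+^2-x_+A-\kappa x_+A'\big)\big]\\&\le-\mathbb E\big[\Pi\big(\tfrac12x_+^2+\kappa x_+A'\big)\big].\end{aligned} \tag{9}$$

*Rate.* The rate is at most $r(T)+H(V_1,V_3\mid G)$. Apply Lemma 1 with $F$ equal to the density of the law of $(Y_1,B,C)$ given $G=g$ with respect to its unconditional law. This shows that, pointwise,
$$\Pr(V=1\mid G)\to q:=\mathbb E[\Pi\mid G]\ge\tfrac58Q(x).$$
By bounded convergence, the rate is at most $r^*+o(1)$, where $r^*=r(T)+\mathbb E\chi(q)$. By (5),
$$r^*-r(T)\le\mathbb E\big[\Pi\big(\tfrac12x_+^2+\log(1+x_+)+4\big)\big]. \tag{10}$$

*Balance.* Adding (9) and (10) cancels the quadratic terms:
$$r^*+\tfrac12\sum_iw_iD_i^*-J\le\mathbb E\big[\Pi\big(\log(1+x_+)+4-\kappa x_+A'\big)\big]. \tag{11}$$
Write $\hat Y_1=(1-D_{11})Y_1+\xi$, with $\xi$ Gaussian and independent of $Y_1$. Then
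$$x=h_1\tau-\frac{(1-D_{11})(Y_1-\tau)+\xi}{h_1}.$$
Since $\mathbb E[(Y_1-\tau)^2\mid Y_1>\tau]\le1$, the quantity $\mathbb E[(x_+-h_1\tau)^2\mid Y_1>\tau]$ is bounded uniformly in $\tau$. By Cauchy–Schwarz, replacing $x_+$ by $h_1\tau$ changes the right side of (11) by $O(p)$. That side is therefore at most
$$p\,\big[\log(1+\tau)+O(1)-\kappa h_1\beta'\tau\big],$$
which is negative for large $\tau$. Fix such a $\tau$. ∎

*Proof of Theorem 1.* For $d_1,d_2>0$, let $\Delta>0$ solve $\Delta+c^2\Delta^2=d_1d_2$, and put
$$\psi(d_1,d_2)=\tfrac12\log\frac{1-\rho^2}{\Delta}.$$
By (7), every Gaussian scheme for the pair has rate $\psi(D_{11},D_{22})$.

The map $u\mapsto u+\log(1+c^2e^u)$ is increasing and convex. So $\log\Delta$ is an increasing concave function of $\log d_1+\log d_2$. Hence $\psi$ is smooth and convex, with negative partial derivatives.

Put $w=-2\,\partial_1\psi(d,d)>0$, and choose $t_1=t_2>0$ so that $D_{11}=D_{22}=d$. By convexity and symmetry of $\psi$, this scheme is a minimizer for the weights $(w,w)$, with value $J=\psi(d,d)+wd$.

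At $\varepsilon=0$ we have $Y_3=Y_1$, so the Gaussian scheme $(t_1,t_2,t_3)$ is equivalent to the scheme $(t_1+t_3,t_2)$ for the pair. By (4) and the continuity of $J_G$,
$$\liminf_{\varepsilon\downarrow0}R_G(\Sigma_{\rho,\varepsilon},\mathbf d)\ge J_G\big(\Sigma_{\rho,0},(w,w,0)\big)-wd=\psi(d,d). \tag{12}$$

By (3), the map $(t_1,t_2)\mapsto(D_{11},D_{22})$ has the nonsingular Jacobian $-(D_{ij}^2)$. So Gaussian schemes attain all distortion pairs near $(d,d)$.

Use the scheme of Lemma 2 for a small fraction $\alpha$ of the time. For the rest, use the Gaussian scheme for the pair with distortions
$$d_i'=\frac{d-\alpha^2-\alpha D_i^*}{1-\alpha},$$
again estimating $Y_3$ by the estimate of $Y_1$. As $\varepsilon\downarrow0$, all three average distortions are at most $d-\alpha^2+o(1)$. The limiting rate is at most
$$\alpha r^*+(1-\alpha)\psi(d_1',d_2')=\psi(d,d)+\alpha\Big[r^*+\frac w2(D_1^*+D_2^*)-J\Big]+O(\alpha^2).$$
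The bracket is negative, so for a small fixed $\alpha$ this is less than $\psi(d,d)$. Together with (12), this proves the theorem. ∎

**Remark.** Gaussian schemes also fail under a single constraint on $D_1+D_2+D_3$, the criterion emphasized in [5]. Apply Lemma 2 with weights $(2w,w)$ and $w$ large. A minimizer then has $t_1>0$, since $t_1=0$ costs at least $w(1-\rho^2)$ while the minimum is $O(\log w)$. For small $\varepsilon$, the new scheme has $r+\frac w2\sum_iD_i<J_G(\Sigma_{\rho,\varepsilon},(w,w,w))$.

## 4. Proof of Theorem 2

Put $\lambda=1/(1+\rho^2)$. For an $n$-letter scheme, define
$$\mathcal L(U)=I(Y^n;U)+\frac\lambda2\big[\operatorname{mmse}(Y_1^n\mid U)+\operatorname{mmse}(Y_2^n\mid U)\big]-\lambda n .$$
Sending nothing gives $\mathcal L=0$. We show that long blocks improve on this by a power of $\rho$, whereas blocks of fixed length improve on it only by an exponentially small amount.

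**Proposition A.** For all sufficiently small $\rho$, and then all sufficiently small $\varepsilon>0$, there are $n$ and an $n$-letter scheme with $\mathcal L(U)/n\le-\rho^8/3$.

**Proposition B.** For each $k$ there is $C_k\ge1$ such that, for $\rho\le1/(2C_k)$ and $0<\varepsilon\le\frac12$, every $k$-letter scheme satisfies
$$\mathcal L(U)\ge-2e^{-1/(C_k\rho)}-\sqrt\varepsilon .$$

These imply Theorem 2. Let $r$ and $d$ be the rate and distortions of the scheme in Proposition A, so that $R(\Sigma_{\rho,\varepsilon},d)\le r$. Proposition B is a linear inequality in rate and distortions, so it survives time sharing and limits. Therefore
$$R_k(\Sigma_{\rho,\varepsilon},d)\ge r+\rho^8/3-2e^{-1/(C_k\rho)}-\sqrt\varepsilon .$$
For small $\rho$, and then small $\varepsilon$, this is at least $r+\rho^8/4$.

### Proof of Proposition A

We apply the two flags along many more than $n$ directions in $\mathbb R^n$. Describing a Gaussian block through its extreme projections is familiar from point-to-point coding; see for example [17].

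Fix $\nu>0$, let $n'=\lfloor\nu n\rfloor$, and take unit vectors $u_1,\dots,u_{n'}\in\mathbb R^n$. For each $j$, encoders 1 and 3 generate flags $V_1^j,V_3^j$ from $\langle u_j,Y_1^n\rangle$ and $\langle u_j,Y_3^n\rangle$, using fresh coins. Let $U_1$ and $U_3$ be these lists of flags, and let $U_2$ be constant.

The vector $X_j=(\langle u_j,Y_1^n\rangle,\langle u_j,B^n\rangle,\langle u_j,C^n\rangle)$ is standard normal in $\mathbb R^3$. Put
$$V^j=\max(V_1^j,V_3^j),\qquad f(X_j)=\Pr(V^j=1\mid Y^n),$$
and let $q=\mathbb Ef(X_j)$ and $\mu=\mathbb E[f(X_j)X_j]\in\mathbb R^3$. Subadditivity of entropy gives $I(Y^n;U)\le n'\chi(q)$.

Estimate $Y_1^n$ by $\hat Y=\tau\sum_j(V^j-q)u_j$, and $Y_2^n$ by $\rho\hat Y$. With $\kappa=\lambda\rho\bar\rho$ we have $\lambda(Y_1+\rho Y_2)=Y_1+\kappa B$. Expanding the squares gives
$$\mathcal L(U)\le n'\chi(q)-n'\tau(\mu_1+\kappa\mu_2)+\tfrac12\mathbb E|\hat Y|^2 .$$

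Let $s_{jl}=\langle u_j,u_l\rangle$. For $j\ne l$, the Hermite expansion $f=\sum_if_i$ gives $\operatorname{Cov}(V^j,V^l)=\sum_{i\ge1}s_{jl}^i\|f_i\|^2$. Here $\|f_1\|^2=|\mu|^2$ and $\sum_i\|f_i\|^2\le1$. Thus
$$\mathbb E|\hat Y|^2\le\tau^2\Big[n'q+\sum_{j\ne l}\big(s_{jl}^2|\mu|^2+|s_{jl}|^3\big)\Big].$$
For independent uniform unit vectors, $\mathbb Es_{jl}^2=1/n$ and $\mathbb E|s_{jl}|^3=O(n^{-3/2})$. Fix vectors for which the sum is at most its expectation. Then
$$\limsup_{n\to\infty}\frac{\mathcal L(U)}n\le\nu\Big[\chi(q)-\tau(\mu_1+\kappa\mu_2)+\tfrac12\tau^2q\Big]+\tfrac12\nu^2\tau^2|\mu|^2. \tag{13}$$

Now let $\varepsilon\downarrow0$ on the right side. By Lemma 1 and (6),
$$q\to\tfrac34p,\qquad\mu\to\big(\tfrac34\varphi(\tau),\ \beta p,\ \beta p\big),\qquad\beta=\frac1{8\sqrt{2e}} .$$
Since $\tau p\le\varphi(\tau)\le(\tau+1)p$, the limits satisfy $\mu_1\ge\tau q$, and also $|\mu|\le\tau p$ when $\tau\ge4$. By (5), the limit of the bracket in (13) is at most
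$$p\,[\log(1+\tau)+4-\kappa\beta\tau].$$

Take $\tau=\rho^{-2}$. For small $\rho$ the last expression is at most $-p$. With $\nu=1/(p\tau^4)$, the limit of the right side of (13) is then at most $-\frac12\tau^{-4}=-\frac12\rho^8$. Choose $\varepsilon$ small, and then $n$ large. ∎

### Proof of Proposition B

The plan is to show that, in a nearly optimal scheme of fixed length, encoders 1 and 3 behave almost like one encoder. We then apply a stable form of the two-encoder converse.

Write $\|\cdot\|_1$ for the total variation norm, so that Pinsker's inequality reads $\|P-P'\|_1^2\le2\,\mathrm{KL}(P\|P')$. It is essential that the next bound is linear in the mutual information.

**Lemma 3.** If $U_1,U_2,U_3$ are conditionally independent given $X$, then
$$\|P_U-P_{U_1}\otimes P_{U_2}\otimes P_{U_3}\|_1\le4I(X;U).$$

*Proof.* If $W,W'$ are conditionally independent given $X$, then
$$P_{WW'}-P_W\otimes P_{W'}=\mathbb E\big[(P_{W|X}-P_W)\otimes(P_{W'|X}-P_{W'})\big].$$
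By Pinsker and Cauchy–Schwarz, this has norm at most $2\sqrt{I(X;W)I(X;W')}$. Apply this to $(U_1,(U_2,U_3))$ and then to $(U_2,U_3)$. ∎

Let $\omega(\eta)=\eta\log(e+1/\eta)$. This function is increasing, and $\omega(a\eta)\le a\,\omega(\eta)$ for $a\ge1$.

**Lemma 4.** Let $P,P'$ be laws of a pair $(\xi,O)$, with $\xi$ a standard normal scalar under both. If $\|P-P'\|_1\le\eta$, then
$$|\operatorname{mmse}_P(\xi\mid O)-\operatorname{mmse}_{P'}(\xi\mid O)|\le20\,\omega(\eta).$$

*Proof.* Clip $\xi$ to $[-b,b]$. This moves $\xi$ by at most $e^{-b^2/4}$ in $L^2$, so it changes each mmse by at most $2e^{-b^2/4}$. For the clipped variable, estimators may be taken in $[-b,b]$, so the two mmse values differ by at most $4b^2\eta$. Take $b^2=4\log(e+1/\eta)$. ∎

Now fix a $k$-letter scheme. We may assume that its rate is finite and that $\rho\le\frac12$. We omit the superscript $k$.

**Step 1: reduction.** Let $X=(Y_1,B)$, a standard normal vector in $\mathbb R^{2k}$. Regard $C$ as part of the randomness of encoder 3. Then the $U_i$ are conditionally independent given $X$, and $U_i$ depends on $X$ only through $\ell_i(X)$, where
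$$\ell_1(X)=Y_1,\qquad\ell_2(X)=Y_2,\qquad\ell_3(X)=\frac{Y_1+\varepsilon B/\sqrt2}{\sqrt{1+\varepsilon^2/2}} .$$
The vectors $X_\pm=(Y_1\pm Y_2)/\sqrt{2(1\pm\rho)}$ are orthonormal coordinates for $X$. Put
$$m_\pm=\mathbb E[X_\pm\mid U],\qquad a_\pm=\mathbb E|m_\pm|^2,\qquad v=\frac{1-\rho}{1+\rho}\in[\tfrac13,1),$$
and
$$\delta=I(X;U)-\tfrac12(a_++a_-).$$
By (2), $\delta\ge0$. Since $I(Y;U)\ge I(X;U)$,
$$\begin{aligned}\mathcal L(U)&\ge I(X;U)-\frac\lambda2\big[(1+\rho)a_++(1-\rho)a_-\big]\\&=\delta-\frac{\lambda\rho(1+\rho)}2\,(va_+-a_-).\end{aligned} \tag{14}$$
It remains to bound $va_+-a_-$ in terms of $\delta$.

**Step 2: smoothing.** Let $\tilde X=\sqrt{1-\varepsilon}\,X+\sqrt\varepsilon\,N$, with $N$ an independent standard normal vector. A tilde denotes a quantity defined from $\tilde X$ in place of $X$. In particular $\tilde a_\pm=(1-\varepsilon)a_\pm$. Since $I(X;U)=I(\tilde X;U)+I(X;U\mid\tilde X)$,
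$$\tilde\delta+I(X;U\mid\tilde X)=\delta+\tfrac\varepsilon2(a_++a_-)\le\delta+k\varepsilon. \tag{15}$$
Both terms on the left are nonnegative.

**Step 3: merging encoders 1 and 3.** Apply Lemma 3 conditionally on $\tilde X$. By (15),
$$\mathbb E\,\Big\|P_{U|\tilde X}-\bigotimes_iP_{U_i|\tilde X}\Big\|_1\le4(\delta+k\varepsilon).$$
Given $\tilde X$, the vector $\ell_i(X)$ has law $\mathcal N(\sqrt{1-\varepsilon}\,\ell_i(\tilde X),\varepsilon I)$. Hence $P_{U_i|\tilde X}=K_i(\cdot\mid\ell_i(\tilde X))$ for a kernel $K_i$. Pinsker's inequality for these Gaussian laws gives
$$\|K_i(\cdot\mid y)-K_i(\cdot\mid y')\|_1\le|y-y'|/\sqrt\varepsilon .$$
Also $\mathbb E|\ell_3(\tilde X)-\ell_1(\tilde X)|\le\varepsilon\sqrt k$.

Let $P$ be the law of $(\tilde X,U)$. Let $P'$ be the law under which $\tilde X$ is standard normal and $U_1,U_2,U_3$ are drawn independently from $K_1(\cdot\mid\tilde Y_1)$, $K_2(\cdot\mid\tilde Y_2)$ and $K_3(\cdot\mid\tilde Y_1)$. We have shown that
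$$\|P-P'\|_1\le\eta:=4(\delta+k\varepsilon)+\sqrt{k\varepsilon}.$$

**Step 4: the two-encoder argument.** As in [4, 7], introduce side information that makes the two sources independent. Under both laws, let
$$S=\tilde X_++N',\qquad N'\sim\mathcal N\big(0,\tfrac v{1-v}I\big)\text{ independent}.$$
Then $\operatorname{Cov}(\tilde X_+\mid S)=vI$, so $\tilde Y_1$ and $\tilde Y_2$ are independent given $S$.

Under $P'$ they remain independent given $(S,U)$. Their conditional covariance vanishes, which gives
$$\operatorname{mmse}_{P'}(\tilde X_+\mid S,U)=v\operatorname{mmse}_{P'}(\tilde X_-\mid S,U).$$
Applying Lemma 4 to each of the $2k$ coordinates, we obtain, under $P$,
$$v\operatorname{mmse}(\tilde X_-\mid S,U)\le\operatorname{mmse}(\tilde X_+\mid S,U)+40k\,\omega(\eta). \tag{16}$$

The estimator $v\tilde m_++(1-v)S$ shows that
$$\operatorname{mmse}(\tilde X_+\mid S,U)\le vk-v^2\tilde a_+. \tag{17}$$

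For the left side of (16), pass both $P_{\tilde X|U}$ and $\mathcal N(\tilde m,I)$ through the channel $\tilde X\mapsto(S,\tilde X_-)$. Under the second law, $\tilde X_-$ is independent of $S$. By (2), data processing and the chain rule,
$$\tilde\delta\ge\mathbb E\,\mathrm{KL}\big(P_{\tilde X_-|S,U}\,\|\,\mathcal N(\tilde m_-,I)\big)\ge\tfrac12\mathbb E\big|\mathbb E[\tilde X_-\mid S,U]-\tilde m_-\big|^2 .$$
Therefore
$$\operatorname{mmse}(\tilde X_-\mid S,U)\ge k-\tilde a_--2\tilde\delta. \tag{18}$$
Combining (16)–(18) and using $v\ge\frac13$ gives
$$v\tilde a_+-\tilde a_-\le2\tilde\delta+120k\,\omega(\eta).$$

**Step 5: conclusion.** Put $s=\delta+\sqrt\varepsilon$. Then $\tilde\delta\le ks$ and $\eta\le5ks$. Hence $va_+-a_-\le C_k\,\omega(s)$ for a constant $C_k\ge1$ depending only on $k$. Since $\lambda(1+\rho)/2\le1$, (14) gives
$$\mathcal L(U)\ge s-C_k\rho\,\omega(s)-\sqrt\varepsilon .$$

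Assume $C_k\rho\le\frac12$, and define $s_0$ by $C_k\rho\log(e+1/s_0)=1$. Then $s_0\le2e^{-1/(C_k\rho)}$.

- If $s\ge s_0$, then $s-C_k\rho\,\omega(s)\ge0$.
- If $s<s_0$, then $C_k\rho\,\omega(s)\le C_k\rho\,\omega(s_0)=s_0$.

In both cases $\mathcal L(U)\ge-s_0-\sqrt\varepsilon$. ∎

## 5. Proof of Theorem 3

### Part (a)

Write $c=c_L$, so that $c>1$ and $c(c-1)=(L-1)/4$. Since $J_G$ is nondecreasing in $w$, it suffices in (4) to consider strictly positive weights. Fix such weights and let $W=\operatorname{diag}(w)$. Define
$$g(x)=\begin{cases}x,&0\le x\le c,\\ c+c\log(x/c),&x>c,\end{cases}\qquad\Psi(D)=\tfrac12\operatorname{tr}g\big(W^{1/2}DW^{1/2}\big).$$
The function $g$ is continuously differentiable, with $g'(x)=\min(1,c/x)$.

Let $T$ minimize $r(T)+\Psi(D(T))$ over nonnegative diagonal matrices. A minimizer exists because $r$ is coercive and $\Psi\ge0$. Let $x_1,\dots,x_L$ be the eigenvalues of $M=W^{1/2}D(T)W^{1/2}$.

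Every partial derivative at $T$ is nonnegative. Multiply the $j$th by $2w_j$ and sum over $j$. By (3), this gives $\operatorname{tr}M-\operatorname{tr}\big(M^2g'(M)\big)\ge0$, that is,
$$\sum_{i=1}^Lx_i\big(\min(x_i,c)-1\big)\le0 .$$
Each term is at least $-\frac14$, and a term with $x_i>c$ exceeds $(L-1)/4$. So all $x_i\le c$, and $\Psi(D(T))=\frac12\operatorname{tr}WD(T)$. Comparing $T$ with the zero matrix,
$$J_G(\Sigma,w)\le r(T)+\Psi(D(T))\le\Psi(\Sigma).$$

Let $D'\preceq\Sigma$ attain $R_c$. For $0<x'\le x$ we have $g(x)\le x'+c\log(x/x')$. Apply this to the ordered eigenvalues of $W^{1/2}D'W^{1/2}\preceq W^{1/2}\Sigma W^{1/2}$. The result is
$$\Psi(\Sigma)\le\tfrac12w\cdot d+cR_c.$$
By (4), $R_G\le cR_c$.

For sharpness, take unit variances, all correlations equal to $\varrho=1/(1+\sqrt L)$, and equal distortions $d\uparrow1$. For such sources, $R$ is the infimum of $r(T)$ subject to $D_{ii}(T)\le d$, by [4]. This infimum tends to zero, so the relevant $T$ tend to zero. As $T\to0$,
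$$r(T)\sim\tfrac12\operatorname{tr}T,\qquad\operatorname{tr}(\Sigma-D(T))\sim\big(1+(L-1)\varrho^2\big)\operatorname{tr}T .$$
A centralized encoder can instead describe the principal component alone. Hence
$$R\ge\frac{(1-o(1))\,L(1-d)}{2(1+(L-1)\varrho^2)},\qquad R_c\le\frac{(1+o(1))\,L(1-d)}{2(1+(L-1)\varrho)} .$$
Finally, $\frac{1+(L-1)\varrho}{1+(L-1)\varrho^2}=c_L$. ∎

### Parts (b) and (c)

We use the theorem of Krithivasan and Pradhan [12]. Two encoders that observe positively correlated Gaussian sources can convey their difference, of variance $\sigma_0^2$, with distortion $D\le\sigma_0^2$, whenever
$$e^{-2r_1}+e^{-2r_2}\le D/\sigma_0^2.$$
In particular, sum rate $\log8$ suffices for $D=\sigma_0^2/4$.

We also use the following consequence of (4) and the continuity of $J_G$. Suppose $\Sigma_\varepsilon\to\Sigma_0$, and every Gaussian scheme for $\Sigma_0$ satisfies $\sum_{j\in\mathcal I}\mathbb E(\mathbb E[Y_j\mid U])^2\le\Lambda r$ for some index set $\mathcal I$. Taking weights $2/\Lambda$ on $\mathcal I$ and zero elsewhere gives
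$$\liminf_{\varepsilon\downarrow0}R_G(\Sigma_\varepsilon,d)\ge\frac1\Lambda\sum_{j\in\mathcal I}\big((\Sigma_0)_{jj}-d_j\big). \tag{19}$$

Below, $X,\Theta,N_j,C_j$ are independent standard normal variables.

*Part (b).* Let $m=L-2$ and $\sigma^2=\sqrt m$. Put
$$Y_j=X+\sigma N_j\quad(j\le m),\qquad Y_{m+1}=\Theta,\qquad Y_{m+2}=\Theta+\varepsilon X .$$
Take $d_j=\sigma^2+\frac14$ for $j\le m$, and $d_{m+1}=d_{m+2}=2$. For $0<\varepsilon\le1$, the last two encoders can convey $X$ with distortion $\frac14$ at sum rate $\log8$. Their estimate is independent of the $N_j$, so $0<R\le\log8$.

At $\varepsilon=0$, the last two sources are independent of the others. Consider a Gaussian scheme of rate $r$, and put $a=\sum_{j\le m}t_j/(1+\sigma^2t_j)$. Then $\mathbb E(\mathbb E[X\mid U])^2=a/(1+a)\le a$, and
$$2r\ge2I(N;U\mid X)=\sum_{j\le m}\log(1+\sigma^2t_j)\ge\sigma^2a .$$
By (2), $\sum_j\mathbb E(\mathbb E[N_j\mid U])^2\le2r$. Therefore
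$$\sum_{j\le m}\mathbb E(\mathbb E[Y_j\mid U])^2\le2m\cdot\frac{2r}{\sigma^2}+2\sigma^2\cdot2r=8\sqrt m\,r .$$
By (19), $\liminf R_G\ge3\sqrt m/32$. Since $3/(32\log8)>1/23$, part (b) follows for small $\varepsilon$.

*Part (c).* Let $\sigma^2=\sqrt L$, and put
$$Y_j=(-1)^jX+\sigma N_{j\bmod m}+\varepsilon C_j,\qquad d_j=\sigma^2+\tfrac12,\qquad j\in\mathbb Z_L .$$
The covariance is circulant and positive definite. Since $m$ is odd, $Y_0-Y_m=2X+\varepsilon(C_0-C_m)$. So sum rate $\log8$ yields an estimate $\hat X$ of $X$ with distortion at most $\frac14+O(\varepsilon)$.

Reconstruct $Y_j$ as $(-1)^j\hat X$. The cross terms between $X-\hat X$ and $N_{j\bmod m}$ cancel for the indices $j$ and $j+m$. The average distortion is thus at most $\sigma^2+\frac14+O(\varepsilon)$. Time sharing over cyclic shifts equalizes the distortions, so $R\le\log8$ for small $\varepsilon$.

At $\varepsilon=0$, consider a Gaussian scheme of rate $r$, and put $a=\sum_jt_j$. Then
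$$2r\ge2I(N;U\mid X)=\sum_{l=0}^{m-1}\log\big(1+\sigma^2(t_l+t_{l+m})\big)\ge\log(1+\sigma^2a).$$
Revealing $N$ can only improve the estimate of $X$. Together with concavity of the logarithm, this gives
$$\mathbb E(\mathbb E[X\mid U])^2\le\min(a,1)\le\frac{\log(1+\sigma^2a)}{\log(1+\sigma^2)}\le\frac{4r}{\log L}.$$
Using the same cancellation, (2), and $\log L\le\sqrt L$,
$$\begin{aligned}\sum_j\mathbb E(\mathbb E[Y_j\mid U])^2&=L\,\mathbb E(\mathbb E[X\mid U])^2+2\sigma^2\sum_l\mathbb E(\mathbb E[N_l\mid U])^2\\&\le\frac{8L}{\log L}\,r .\end{aligned}$$
By (19), $\liminf R_G\ge\frac1{16}\log L$. The weights used are all equal, so the bound also holds under a total distortion constraint. ∎

## 6. What remains open

These results settle whether the Berger–Tung sum rate is always optimal for Gaussian sources, but they do not determine $R(\Sigma,d)$ for $L\ge3$. Any formula for it must be discontinuous at some singular covariance matrices. Indeed, $R(\Sigma_{\rho,0},\mathbf d)=\psi(d,d)$ by [4], while Section 3 shows that $R(\Sigma_{\rho,\varepsilon},\mathbf d)$ stays a fixed amount below this value as $\varepsilon\downarrow0$.

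The source in Theorem 2 depends on $k$. Whether a single Gaussian source has $R<R_k$ for every $k$ is left open, as is the exact constant in $\sup R_G/R=\Theta(\sqrt L)$.
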